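\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Cor}{Corollary}
\theoremstyle{definition}
\newtheorem{Def}{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\n}{\nabla}
\newcommand{\del}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\vt}{\vartheta}
\newcommand{\reg}{{\mathrm{reg}}}
\newcommand{\scal}{\mathrm{scal}}
\newcommand{\tr}{\mathrm{tr}\,}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calN}{\mathcal{N}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Global and infinitesimal rigidity of Euclidean cone-manifolds\\ and the Stoker problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mazzeo and Montcouquiol proved that a first-order deformation of a closed Euclidean cone $3$-manifold which fixes the cone angles, all less than $2\pi$, also fixes the links of the vertices. We strengthen this in two directions. The first is global. If a cone $3$-manifold with a vertex is glued from two convex pieces sharing an edge, then every Euclidean cone structure of the same topological type, whose angles are no larger, has the same angles and the same linear holonomy. The singular graphs inside the pieces are arbitrary. This extends Stoker's conjecture to convex polyhedra with interior cone singularities. The second removes the restriction on the dimension: we prove the infinitesimal theorem, and a local version of it, for all closed Euclidean cone-manifolds with angles at most $2\pi$, whatever their stratification. Both proofs rest on a self-adjointness theorem for Dirac operators on polyhedral spaces.
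\end{abstract}

\section{Introduction}

Stoker \cite{Stoker} asked in 1968 whether the dihedral angles of a convex Euclidean polyhedron determine the angles of its faces. Doubling the polyhedron turns this into a question about cone-manifolds with cone angles less than $2\pi$. In that generality Mazzeo and Montcouquiol \cite{MM} answered its infinitesimal form. They showed that an angle-preserving infinitesimal deformation of a closed three-dimensional cone-manifold is trivial in the hyperbolic case, and preserves the spherical links of the vertices in the Euclidean case.

For polyhedra the global question has since been settled. The Euclidean case is due to Wang and Xie \cite{WX}, in all dimensions; other proofs were given by Bi \cite{Bi} and by Gortler, Theran and Winter \cite{GTW}, and Winter \cite{Winter} gave a direct proof of the infinitesimal statement. Li and Xiang \cite{LX} recently treated hyperbolic polyhedra in dimension three. Less is known for cone-manifolds. The local theory in the hyperbolic case is due to Hodgson and Kerckhoff \cite{HK}, Montcouquiol \cite{Mo} and Wei\ss{} \cite{We}. In the Euclidean case, the global theorem of Porti and Wei\ss{} \cite{PW} requires all angles to be at most $\pi$, which forces the vertices to be trivalent.

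This paper concerns the Euclidean half of the theorem of \cite{MM}. The regular part $M_\reg$ of a Euclidean cone-manifold has a flat tangent bundle, whose holonomy is the \emph{linear holonomy} of $M$. For a doubled polyhedron it records the normals to the faces. A \emph{convex splitting} of a closed cone $3$-manifold is a decomposition into two convex pieces with common boundary, both of which are strictly convex along some common edge (Definition~\ref{def:split}).

\begin{Thm}[Global rigidity]\label{thm:global}
Let $M$ and $M'$ be closed orientable three-dimensional Euclidean cone-manifolds with all cone angles less than $2\pi$, and let $\varphi:M\to M'$ be a piecewise linear homeomorphism carrying singular locus onto singular locus. Suppose that $M'$ has a vertex and a convex splitting, and that the cone angle of each edge of $M$ is at most that of its image.

Then corresponding cone angles are equal and $\varphi$ preserves the linear holonomy. More precisely, there is a parallel isometry between $TM_\reg$ and $\varphi^*TM'_\reg$ which matches the oriented directions of corresponding edges.
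\end{Thm}

No splitting is assumed for $M$, and the two structures need not be close. The angles may lie anywhere in $(0,2\pi)$, and the vertices may have any valence. Doubling gives a statement about \emph{convex cone-polyhedra}, that is, compact orientable Euclidean cone $3$-manifolds with nonempty convex polyhedral boundary and interior cone angles less than $2\pi$.

\begin{Cor}\label{cor:poly}
Let $P$ and $P'$ be convex cone-polyhedra, with a vertex and a boundary edge, related by a piecewise linear homeomorphism which matches their edges. Suppose that every dihedral angle and cone angle of $P$ is at most the corresponding angle of $P'$. Then these angles are equal, and the angle between any two edges, measured by parallel transport along a path of regular points, is the same in $P$ and $P'$.

In particular, consider the piecewise Euclidean metrics on a triangulated $3$-ball for which the total angle is less than $2\pi$ at every interior edge and less than $\pi$ at every boundary edge. Such a metric is determined up to scale by these angles.
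\end{Cor}

When there are no interior singularities, the first part is Stoker's conjecture in dimension three. Our second theorem needs no splitting and holds in every dimension. We describe deformations by the edge lengths $\ell$ of a triangulation, and write $\alpha(\ell)$ for the list of total angles around its simplices of codimension two.

\begin{Thm}[Infinitesimal and local rigidity]\label{thm:local}
Let $M$ be a closed Euclidean cone-manifold of dimension $n\ge3$, triangulated with edge lengths $\ell$, and with all cone angles at most $2\pi$.
\begin{itemize}
\item[a)] Every first-order variation of $\ell$ which preserves $\alpha$ is tangent to an actual deformation which preserves $\alpha$, the linear holonomy, and the tangent cone along every simplex.
\item[b)] If $\ell'$ is close enough to $\ell$ and either $\alpha(\ell')\le\alpha(\ell)$ or $\alpha(\ell')\ge\alpha(\ell)$ entrywise, then $\alpha(\ell')=\alpha(\ell)$, and the two metrics have the same linear holonomy and the same tangent cones.
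\item[c)] The metrics on this triangulation with cone angles $\alpha(\ell)$ give rise to only finitely many linear holonomies and tangent cones.
\end{itemize}
\end{Thm}

For $n=3$, part a) contains the Euclidean statement of \cite{MM}, expressed through edge lengths.

These results fall short of the full Stoker problem for cone-manifolds. We do not know whether Theorem~\ref{thm:global} holds without a convex splitting. Also, at a general vertex it gives equality of the holonomies of the two links, and we do not prove that the links are isometric. We obtain nothing new in the hyperbolic case.

To compare two metrics we twist the Dirac operator of one by the spinor bundle of the other. This method is due to Llarull \cite{Ll} and Goette and Semmelmann \cite{GS}, and was brought to polyhedra by Wang, Xie and Yu \cite{WXY,WX}. A closed $3$-manifold has no index to produce a harmonic section, so we use spectral flow instead, as Li, Su and Wang \cite{LSW} did for convex hypersurfaces. The required loop of flat connections comes from bending along the splitting surface, in the manner of Thurston and Johnson--Millson \cite{JM}. The main geometric point is that convexity prevents bending from increasing the curvature carried by any edge. On the analytic side, we replace the asymptotic expansions of \cite{MM} by an $H^1$ estimate that holds at singularities of any depth. Its one-step version is the familiar spectral criterion of \cite{Chou,BS}, and the induction over links is in the spirit of Cheeger \cite{Ch} and of \cite{WXY}.

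The paper is organized as follows. Section~\ref{sec:geom} collects the geometry that we need, and Section~\ref{sec:def} constructs three kinds of deformations. Section~\ref{sec:dirac} contains the analysis. The two theorems are proved in Sections~\ref{sec:global} and~\ref{sec:local}.

\section{Geometry of cone-manifolds}\label{sec:geom}

\subsection*{Cone-manifolds and their tangent cones}

By a closed \emph{Euclidean cone-manifold} of dimension $n$ we mean a finite connected complex of Euclidean $n$-simplices, glued isometrically, in which each $(n-1)$-simplex lies in exactly two $n$-simplices and each simplex of codimension at least two has connected link. The cone-manifolds of \cite{MM} admit such triangulations, by \cite{LP}. We call simplices of codimension one and two \emph{facets} and \emph{ridges}. The \emph{cone angle} of a ridge is the sum of the dihedral angles around it.

The complement $M_0$ of the $(n-2)$-skeleton is a connected flat Riemannian manifold. It lies in the regular part $M_\reg$, the set of points near which $M$ is Euclidean. Near an interior point of a $k$-simplex, $M$ is isometric to its \emph{tangent cone} $\R^k\times C$, where $C$ is the cone over the spherical link of the simplex.

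If all cone angles are at most $2\pi$, then every tangent cone is an Alexandrov space of nonnegative curvature \cite[2.9]{BGP}. We use the splitting theorem for such spaces \cite[Theorem 10.5.1]{BBI}: if one contains a line, it is a product with that line.

\begin{Lem}\label{lem:split}
Let $X$ be a tangent cone with cone angles at most $2\pi$, and let $\xi\ne0$ be a parallel vector field on $X_0$. Then $X=\R\times X'$, with $\xi$ tangent to the first factor.
\end{Lem}

\begin{proof}
Assume $|\xi|=1$. The inner product of $\xi$ with the position vector is a $1$-Lipschitz function with gradient $\xi$. Hence any complete integral curve of $\xi$ is a line.

An integral curve that stops in finite time converges to a point of the $(n-2)$-skeleton. It is eventually radial in the tangent cone at that point, so its last segment lies in one cell and ends on a ridge. Such curves fill a countable union of hypersurfaces. Thus a complete integral curve exists, and $X$ splits along it. The unit field of the factor $\R$ is parallel and agrees with $\xi$ at one point, hence everywhere.
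\end{proof}

\subsection*{Three-dimensional cone-manifolds}

In Theorem~\ref{thm:global} the underlying spaces are manifolds. The singular locus $\Sigma=M\setminus M_\reg$ is a graph. Its \emph{vertices} are its points of valence at least three, and its \emph{edges} are the remaining geodesic arcs and circles; see \cite[\S2]{MM}. By Lemma~\ref{lem:split}, there is no nonzero parallel vector field near a vertex.

The link of a vertex is a spherical cone metric on $S^2$. We need the following theorem of Troyanov \cite{Tr} and Luo and Tian \cite{LT}. Given $k\geq3$ distinct points of the Riemann sphere and numbers $\kappa_i\in(0,2\pi)$, a conformal spherical metric with cone angles $2\pi-\kappa_i$ at these points exists if and only if
\begin{equation}\label{eq:LT}
\sum_j\kappa_j<4\pi\qquad\text{and}\qquad \kappa_i<\sum_{j\ne i}\kappa_j\quad\text{for all }i.
\end{equation}
It is unique, and it depends smoothly on the points and the angles \cite{MW}.

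\begin{Def}\label{def:split}
A \emph{convex splitting} of a closed cone $3$-manifold is a decomposition $P_1\cup P_2$ into two polyhedral submanifolds with common boundary $F=P_1\cap P_2$, such that the dihedral angles $\gamma_1,\gamma_2$ of $P_1,P_2$ are at most $\pi$ along every segment of $F$, and are both less than $\pi$ along some segment.
\end{Def}

Off $\Sigma$ we have $\gamma_1+\gamma_2=2\pi$, so $F\setminus\Sigma$ is totally geodesic. The double of a convex cone-polyhedron with a boundary edge has a convex splitting, but in general the two pieces need not be isometric.

\section{Geometric deformation theory}\label{sec:def}

In the first two subsections $M$, $M'$ and $\varphi$ are as in Theorem~\ref{thm:global}. We write $g$ and $g'$ for the two metrics, and $2\pi a\le 2\pi a'$ for the cone angles of a pair of corresponding edges. Angular coordinates $\vt$ take values in $\R/2\pi\Z$.

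\subsection*{Joining two cone metrics}

The conclusion of Theorem~\ref{thm:global} is unchanged by an isotopy of $\varphi$ which respects the singular loci.

\begin{Prop}\label{prop:path}
After such an isotopy, $\varphi$ is a diffeomorphism of regular parts. Identifying $M$ with $M'$ by $\varphi$, there are smooth metrics $h_t$ on $M_\reg$, $0\le t\le1$, with the following properties.
\begin{itemize}
\item[i)] $h_0=g'$ and $h_1=g$. The family is continuous in $C^\infty_{\mathrm{loc}}$ and uniformly equivalent to $g'$.
\item[ii)] On a fixed neighbourhood of $\Sigma$, each $h_t$ is a Euclidean cone metric. Near each edge it has the form
\begin{equation}\label{eq:edge}
d\rho^2+a_t^2\rho^2\big(d\vt+b_t(y)\,dy\big)^2+c_t(y)^2dy^2,\qquad a_t=(1-t)a'+ta,
\end{equation}
in coordinates independent of $t$.
\end{itemize}
\end{Prop}

\begin{proof}
At each vertex, $\varphi$ determines an isotopy class of homeomorphisms between the two links. Join the two marked conformal structures by a path in Teichm\"uller space, and interpolate the angles linearly. The conditions \eqref{eq:LT} are convex, so we obtain spherical cone metrics $k_t$ on the link in $M'$. Here $k_0$ is the given metric, and $k_1$ is the pull-back of the link in $M$ by a diffeomorphism in the prescribed class. After straightening geodesic polar coordinates by an isotopy, we may assume that
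\[
k_t=du^2+a_t^2\sin^2u\,d\vt^2
\]
near each cone point, in fixed coordinates.

Regular neighbourhoods of a graph are unique up to isotopy, and piecewise linear homeomorphisms of $3$-manifolds can be smoothed. We may therefore take $\varphi$ to be a diffeomorphism off $\Sigma$, to be the cone on the chosen diffeomorphism near each vertex, and to have the form
\[
(\rho,\vt,y)\longmapsto(\rho,\vt+f_1(y),f_2(y))
\]
in cylindrical coordinates near each edge. Then $g'$ and $g$ both have the form \eqref{eq:edge}, with $b=0$ and $c=1$ near the vertices.

Interpolate $b$ and $c$ linearly along the edges, and use $dr^2+r^2k_t$ near the vertices. These metrics are flat and agree on overlaps. Finally, patch them to $(1-t)g'+tg$ with a fixed cutoff function.
\end{proof}

\subsection*{Bending a flat connection}

The metric $g'$ and an orientation make $\calE=\R\oplus TM_\reg$ a bundle of quaternion algebras. In a local oriented orthonormal frame, the Levi-Civita connection of $g'$ is $v\mapsto dv+[\omega',v]$, where $\omega'$ is a $1$-form with values in the imaginary quaternions. Near an edge we use the \emph{polar frame} $e_1,e_2,e_3$, whose vectors are radial, angular and parallel to the edge. In this frame $\omega'=\frac12a'e_3\,d\vt$ along the meridian circles.

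Let $\nu$ be the unit normal to $F\setminus\Sigma$ pointing into $P_2$. It is parallel along this surface, and so extends to a parallel field on a tubular neighbourhood of it in $M_\reg$. Choose a smooth function $\eta:M_\reg\to[0,1]$ which, outside a smaller closed tubular neighbourhood, equals $0$ on $P_1$ and $1$ on $P_2$. Define
\[
\omega_s=\omega'+\frac s2\,\nu\,d\eta,\qquad s\in\R.
\]
Since $\nu$ is parallel, $\omega_s$ is flat. The field $\exp(\pi\eta\nu)$ extends by $1$ on $P_1$ and by $-1$ on $P_2$. It is therefore a global gauge transformation, and it carries $\omega_s$ to $\omega_{s+2\pi}$.

The holonomy of $\omega_s$ around a meridian, computed in the polar frame, is a unit quaternion. Write its real part as $\cos\pi a'(s)$ with $0\le a'(s)\le1$. By flatness this number depends only on the edge, and $a'(0)=a'$.

\begin{Lem}\label{lem:bend}
For every edge and every $s$ we have $a'(s)\ge a'$. For at least one edge the inequality is strict whenever $s\notin2\pi\Z$.
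\end{Lem}

\begin{proof}
If the edge has a point outside $F$, then it has a meridian disjoint from $F$, and $a'(s)=a'$.

Otherwise a generic small meridian crosses $F$ twice, and passes through wedges of angles $\gamma_1$ and $\gamma_2$ with $\gamma_1+\gamma_2=2\pi a'$. At one crossing $\nu=e_2$ and $\eta$ increases by $1$. At the other $\nu=-e_2$ and $\eta$ decreases by $1$. So each crossing contributes the same factor $u=\exp(se_2/2)$. Up to conjugation and inversion, the holonomy is
\[
\exp(\gamma_1e_3/2)\,u\,\exp(\gamma_2e_3/2)\,u .
\]
Since $ue_3u=e_3$ and $u^2=\cos s+e_2\sin s$, its real part is
\[
\cos\pi a'(s)=\cos\frac{\gamma_1}2\cos\frac{\gamma_2}2\,\cos s-\sin\frac{\gamma_1}2\sin\frac{\gamma_2}2 .
\]
The coefficient of $\cos s$ is nonnegative because $\gamma_1,\gamma_2\le\pi$, and it is positive where both are less than $\pi$.
\end{proof}

\subsection*{Deformations with fixed linear holonomy}

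Now let $M$ be as in Theorem~\ref{thm:local}. We identify the direction spaces of two adjacent $n$-simplices by unfolding across their common facet. Let $\calZ$ be the vector space of families $Z=(Z_T)$, where $Z_T$ is an endomorphism of the direction space of the $n$-simplex $T$, such that
\begin{equation}\label{eq:compat}
Z_Tu=Z_{T'}u\qquad\text{for all $u$ parallel to the facet }T\cap T'.
\end{equation}
For small $Z$, the simplices $(I+Z_T)T$ define new edge lengths $\ell_Z$.

\begin{Prop}\label{prop:Z}
For small $Z\in\calZ$, the metrics $\ell_Z$ and $\ell$ have the same linear holonomy, the same cone angles and the same tangent cones.
\end{Prop}

\begin{proof}
By \eqref{eq:compat}, the new simplices fit together with the same linear gluing maps as the old ones. Hence the linear holonomy is unchanged, and by continuity so are the cone angles.

The tangent cone $C_v$ at a vertex $v$ of the triangulation is a union of simplicial cones spanned by edge vectors $u_e$. The new cone is obtained by replacing each $u_e$ with $u_e+\xi_e$, where $\xi_e=Z_Tu_e$. We make these replacements one edge at a time. None of them changes the gluing maps, so it suffices to treat one, with $\xi_e\neq0$.

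By \eqref{eq:compat}, $\xi_e$ defines a parallel vector field on the tangent cone $C_e$ along $e$. By Lemma~\ref{lem:split}, $C_e$ splits off a line in the direction $\xi_e$. Let $\lambda$ be the piecewise linear function on $C_e$ giving the coefficient of $u_e$. The star of the ray $\R_+u_e$ in $C_v$ is the subset $\{\lambda\ge0\}$ of $C_e$. For small $\xi_e$, the map
\[
x\longmapsto x+\max(\lambda(x),0)\,\xi_e
\]
is a homeomorphism of $C_e$, because it is an increasing bijection of each line in the direction $\xi_e$. It fixes $\{\lambda\le0\}$ pointwise. Thus it preserves the star, and extends by the identity to a homeomorphism of $C_v$.

On each simplicial cone of the star, this map pulls the metric back to $|dx+\xi_e\,d\lambda|^2$, which is the new metric. So it is an isometry from the new cone to the old one. It moves each point by a translation of $C_e$, so the tangent cones at all other points are unchanged as well.
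\end{proof}

\section{Dirac operators on cone-manifolds}\label{sec:dirac}

A \emph{Dirac bundle} is a Euclidean vector bundle with a metric connection and a parallel skew-symmetric Clifford multiplication. Its Dirac operator is $D=\sum e_i\n_{e_i}$. If the metric and the bundle are both flat, then $D^2=\n^*\n$. On a flat cone we take $e_1=\del_r$ and trivialize the bundle by radial parallel transport. Then
\[
D=e_1\Big(\del_r+\frac1rB\Big),\qquad B=-\sum_{i\ge2}e_1e_i\n_{e_i},
\]
where $B$ is a formally symmetric operator on the link.

\subsection*{Computations near a ridge}

The link of a ridge is a circle, of length $2\pi a$ say. We say that a flat Dirac bundle is \emph{admissible} if, for every ridge, the operator $B$ on this circle has no eigenvalue in $(0,1)$.

Let $L$ denote Clifford multiplication by $e_1e_2$. In our examples the connection along the circle has the form
\begin{equation}\label{eq:conn}
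\del_\vt+\frac a2L-\frac{\bar a}2R,\qquad 0\le\bar a\le1,
\end{equation}
acting on periodic functions, where $R$ is a constant orthogonal complex structure commuting with $L$. Then $B=\frac12-a^{-1}L(\del_\vt-\frac12\bar aR)$, and its eigenvalues are among the numbers
\begin{equation}\label{eq:eig}
\frac12\pm\frac{k+\bar a/2}{a},\qquad k\in\Z.
\end{equation}
Hence the condition holds at this ridge if $a\le\bar a$. Moreover, when $a<1$, a nonzero parallel section can exist only if $a=\bar a$. The condition also holds at any ridge of angle $2\pi$ across which the flat bundle extends, since the eigenvalues of $B$ are then integers.

The bundle of differential forms, viewed as the Clifford algebra, has the form \eqref{eq:conn} with $\bar a=a$ and $R$ equal to right multiplication by $e_1e_2$. It is therefore admissible if all cone angles are at most $2\pi$, and in that case $D=d+\delta$.

\subsection*{Self-adjointness}

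Let $H^1$ be the space of $L^2$ sections $\psi$ over the complement of the $(n-2)$-skeleton with $\n\psi\in L^2$. In a compact region, the $\e$-neighbourhood of this skeleton has volume $O(\e^2)$. So there are logarithmic cutoff functions $\chi_j$, vanishing near the skeleton, with
\begin{equation}\label{eq:cut}
0\le\chi_j\le1,\qquad\chi_j\to1\ \text{a.e.},\qquad\|d\chi_j\|_{L^2}\to0.
\end{equation}
A section in $H^1$ is the limit of its bounded truncations $\psi/\max(1,|\psi|/N)$. It follows that a section in $H^1$ with bounded support is an $H^1$ limit of smooth sections compactly supported off the skeleton. In the flat case this gives
\begin{equation}\label{eq:weitz}
\|\n\psi\|=\|D\psi\|
\end{equation}
for all such sections.

\begin{Thm}\label{thm:reg}
Let $X=\R^k\times C$ be a tangent cone of a Euclidean cone-manifold, carrying an admissible flat Dirac bundle on $X_0$. If $\psi\in L^2$ has bounded support and $D\psi\in L^2$ in the sense of distributions on $X_0$, then $\psi\in H^1$.
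\end{Thm}

\begin{proof}
We use induction on $m=\dim C$. For $m\le1$ this is interior elliptic regularity. The assertion is local, as one sees with a Lipschitz partition of unity.

\emph{Reduction to $k=0$.} Let $\psi_\e$ be the mollification of $\psi$ in the $\R^k$ variables. Its derivatives in these variables lie in $L^2$, and $\|D\psi_\e\|\le\|D\psi\|$. Thus the Dirac operator of $C$, applied to $\psi_\e$, also lies in $L^2$. The case $k=0$, together with \eqref{eq:weitz} on almost every slice, shows that $\psi_\e\in H^1$. Then \eqref{eq:weitz} on $X$ gives $\|\n\psi_\e\|\le\|D\psi\|$, and we let $\e\to0$.

\emph{The case $m=2$.} Expand $\psi$ in eigensections of $B$. The partial sums converge in the graph norm of $D$, so by \eqref{eq:weitz} it is enough to treat one term $u(r)\phi$, with $B\phi=\mu\phi$. Put $z=\log r$. The hypothesis says that $f=\del_zu+\mu u$ lies in $L^2(dz)$, that $u\in L^2(e^{2z}dz)$, and that $u=0$ for large $z$.

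If $\mu=0$, then $\phi$ is parallel and there is nothing to prove. If $\mu<0$, then
\[
u(z)=-\int_z^\infty e^{-\mu(z-z')}f(z')\,dz'.
\]
If $\mu\ge1$, the homogeneous solution $e^{-\mu z}$ is not in $L^2(e^{2z}dz)$ near $-\infty$, and so
\[
u(z)=\int_{-\infty}^z e^{-\mu(z-z')}f(z')\,dz'.
\]
In both cases Young's inequality puts $u$, and hence $\del_zu$, in $L^2(dz)$. This means that $u\phi\in H^1$. By admissibility there are no other cases.

\emph{The case $m\ge3$.} For sections that are constant along rays, the identity $D^2=\n^*\n$ reads $\n^*\n=B^2-(m-2)B$ on the link. We also have $|B\phi|^2\le(m-1)|\n\phi|^2$ pointwise. For $\phi$ compactly supported in the smooth part of the link, these two facts give $\|B\phi\|^2\ge(m-1)\la B\phi,\phi\ra$. This is Friedrich's inequality \cite{Fr}, in the form
\begin{equation}\label{eq:Fr}
\|A\phi\|\ge\frac{m-1}2\|\phi\|,\qquad A=B-\frac{m-1}2 .
\end{equation}

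Let $w_\e=r/(r+\e)$. For $\phi\in C^\infty_c(C_0)$, put $v=w_\e r^{(m-2)/2}\phi$ and regard it as a section over the cylinder with coordinate $z=\log r$. Then
\[
\|r^{-1}w_\e\phi\|=\|v\|,\qquad
\|w_\e D\phi\|=\Big\|\del_zv+Av+\Big(\frac12-\frac{\e}{r+\e}\Big)v\Big\| .
\]
Since $A$ is symmetric, $\|\del_zv+Av\|^2=\|\del_zv\|^2+\|Av\|^2$. The last coefficient above has absolute value at most $\frac12$. Hence \eqref{eq:Fr} gives
\begin{equation}\label{eq:hardy}
\frac{m-2}2\,\|r^{-1}w_\e\phi\|\le\|w_\e D\phi\| .
\end{equation}

Let $\zeta_\delta$ be a radial cutoff, equal to $0$ for $r\le\delta$ and to $1$ for $r\ge2\delta$, with $|d\zeta_\delta|\le 2/r$. Away from the apex, $C$ is locally a product whose cone factor has smaller dimension. By induction $\zeta_\delta\psi\in H^1$, so \eqref{eq:hardy} applies to it. The error term is bounded by
\[
\|w_\e\,|d\zeta_\delta|\,\psi\|\le \frac2\e\,\|\psi\|_{L^2(r\le2\delta)},
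\]
which tends to zero with $\delta$. Letting first $\delta\to0$ and then $\e\to0$, we find that $\psi/r\in L^2$. Finally
\[
\|\n(\zeta_\delta\psi)\|=\|D(\zeta_\delta\psi)\|\le\|D\psi\|+2\|\psi/r\|
\]
for all $\delta$, and so $\psi\in H^1$.
\end{proof}

\begin{Cor}\label{cor:sa}
Let $M$ be a closed cone-manifold. Give its smooth part a metric which is a Euclidean cone metric near the singular set, and a Dirac bundle which is flat and admissible there. Then $D$ is self-adjoint with domain $H^1$ and has discrete spectrum. Every $\psi\in L^2$ with $D\psi\in L^2$ on the smooth part lies in this domain.
\end{Cor}

\begin{proof}
By density $D$ is symmetric on $H^1$, and by Theorem~\ref{thm:reg} and interior regularity the domain of its adjoint is again $H^1$.

Kato's inequality $|d|\psi||\le|\n\psi|$ and the Sobolev inequality on each simplex bound $\|\psi\|_{L^p}$ by $\|\psi\|_{H^1}$ for some $p>2$. A bounded sequence in $H^1$ therefore cannot concentrate on the singular set. With Rellich's theorem in the interior, this shows that the inclusion $H^1\subset L^2$ is compact.
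\end{proof}

\section{Proof of Theorem \ref{thm:global}}\label{sec:global}

\subsection*{A two-parameter family of operators}

Let $h_t$ be the metrics of Proposition~\ref{prop:path}, and let $\beta_t:(TM_\reg,h_t)\to(TM_\reg,g')$ be the positive self-adjoint isometry. If $e_i$ is an oriented orthonormal frame for $g'$, then $\beta_t^{-1}e_i$ is one for $h_t$. Denote the Levi-Civita form of $h_t$ in this frame by $\omega^{h_t}$. On the quaternion bundle $\calE$ define
\[
\n\Psi=d\Psi+\omega^{h_t}\Psi-\Psi\,\omega_s,\qquad
D_{t,s}\Psi=\sum_ie_i\,\n_{\beta_t^{-1}e_i}\Psi .
\]
These formulas do not depend on the frame. The operator $D_{t,s}$ is a real form of the spinor Dirac operator of $h_t$, twisted by the flat connection $\omega_s$. In particular $D_{t,s}^2=\n^*\n+\frac14\scal(h_t)$.

Near $\Sigma$ the bundle is flat, and we check that it is admissible. By \eqref{eq:edge}, the frame obtained by applying $\beta_t^{-1}$ to the polar frame of $g'$ differs from the polar frame of $h_t$ by a rotation that tends to the identity as $\rho\to0$. This rotation has a single-valued lift to the unit quaternions. A further gauge transformation, acting on the right, puts $\omega_s$ in the form $\frac12a'(s)e_3\,d\vt$ along a meridian. The connection then has the form \eqref{eq:conn}, where $L$ and $R$ are left and right multiplication by $e_3$, and the two parameters are $a_t$ and $a'(s)$. By Lemma~\ref{lem:bend},
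\begin{equation}\label{eq:chain}
a_t\le a'\le a'(s).
\end{equation}

Corollary~\ref{cor:sa} now shows that $D_{t,s}$ is self-adjoint on $L^2(M,h_t)$, with discrete spectrum. On its domain we have
\begin{equation}\label{eq:lich}
\|D_{t,s}\Psi\|^2=\|\n\Psi\|^2+\frac14\int\scal(h_t)\,|\Psi|^2 .
\end{equation}
The scalar curvatures are uniformly bounded, and vanish for $t=0$ and $t=1$.

\begin{Prop}\label{prop:cont}
The spectrum of $D_{t,s}$, counted with multiplicity, depends continuously on $(t,s)$.
\end{Prop}

\begin{proof}
Let $p_j\to p$ be values of $(t,s)$. Choose $\Lambda>0$ such that $\pm\Lambda$ are not eigenvalues of $D_p$, and suppose that $D_p$ has $N$ eigenvalues in $(-\Lambda,\Lambda)$. Approximate the corresponding eigensections in $H^1$ by sections compactly supported in $M_\reg$. The coefficients of $D_{p_j}$ converge on compact sets. So for large $j$ we have $\|D_{p_j}\Psi\|<\Lambda\|\Psi\|$ for all nonzero $\Psi$ in an $N$-dimensional space. Hence $D_{p_j}$ has at least $N$ eigenvalues in $(-\Lambda,\Lambda)$.

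Conversely, take for each $j$ an orthonormal family of eigensections of $D_{p_j}$, of fixed size, with eigenvalues in $[-\Lambda,\Lambda]$. By \eqref{eq:lich}, their covariant derivatives are bounded in $L^2$. The metrics $h_t$ are uniformly equivalent, so the compactness argument of Corollary~\ref{cor:sa} applies uniformly. A subsequence converges in $L^2$ to an orthonormal family, and the eigenvalues converge too. The limits satisfy the eigenvalue equations for $D_p$ on $M_\reg$, so by Corollary~\ref{cor:sa} they are eigensections of $D_p$. The two statements together prove the proposition.
\end{proof}

Since $\omega_s$ and $\omega_{s+2\pi}$ are gauge equivalent, the spectrum is $2\pi$-periodic in $s$. Let $\mathrm{sf}(t)$ be the net number of eigenvalues that cross zero upwards as $s$ runs through one period. By Proposition~\ref{prop:cont}, this spectral flow is well defined and independent of $t$.

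\subsection*{Computation of the spectral flow}

Let $t\in\{0,1\}$ and suppose that $D_{t,s}$ has a nontrivial kernel. By \eqref{eq:lich}, the kernel consists of parallel sections. By \eqref{eq:eig}, we then have $a_t=a'(s)$ at every edge. In view of \eqref{eq:chain} and Lemma~\ref{lem:bend}, this forces
\begin{equation}\label{eq:force}
a_t=a'\ \text{ at every edge},\qquad\text{and}\qquad s\in2\pi\Z .
\end{equation}

\begin{Prop}\label{prop:sf}
We have $\mathrm{sf}(0)=1$.
\end{Prop}

\begin{proof}
By \eqref{eq:force}, we only have to study $s$ near $0$. The connection for $t=s=0$ is the Levi-Civita connection on $\R\oplus TM_\reg$. As $M'$ has a vertex, the kernel of $D_{0,0}$ is spanned by the section $1$.

For small $s$, the operator $D_{0,s}$ thus has exactly one eigenvalue $\lambda_s$ near zero. By the proof of Proposition~\ref{prop:cont}, we can normalize its eigensection $\Psi$ so that $\Psi\to1$ in $L^2$ as $s\to0$. Undo the bending on each side by setting
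\[
\Psi_1=\Psi\exp(-s\eta\nu/2)\ \text{ on }P_1,\qquad
\Psi_2=\Psi\exp\big(s(1-\eta)\nu/2\big)\ \text{ on }P_2 .
\]
Then $D_{0,0}\Psi_i=\lambda_s\Psi_i$ on $P_i$, and $\Psi_2=\Psi_1\exp(s\nu/2)$ on $F$.

By \eqref{eq:lich}, $\|\n\Psi\|=|\lambda_s|\,\|\Psi\|$ tends to zero. Hence $\Psi_i\to1$ in $H^1$ on each simplex, and the traces on $F$ converge to $1$ in $L^2(F)$. The real part of $D_{0,0}\Psi_i$ is minus the divergence of the imaginary part of $\Psi_i$. The divergence theorem therefore gives
\[
\lambda_s\sum_i\int_{P_i}\mathrm{Re}\,\Psi_i
=\int_F\mathrm{Re}\Big(\nu\,\Psi_1\big(1-\exp(s\nu/2)\big)\Big)
=\frac s2\,\mathrm{Area}(F)+o(s).
\]
The sum on the left tends to $\mathrm{Vol}(M')$. So $\lambda_s$ has the sign of $s$ for small $s\neq0$.
\end{proof}

\subsection*{End of the proof}

We conclude that $\mathrm{sf}(1)=1$, so $D_{1,s}$ has a nontrivial kernel for some $s$. By \eqref{eq:force}, corresponding cone angles are equal, and we may take $s=0$. The kernel contains a parallel section $\Psi$ of unit length, which satisfies $d\Psi+\omega^g\Psi=\Psi\omega'$. It follows that
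\[
v\longmapsto\beta_1^{-1}\big(\Psi v\Psi^{-1}\big)
\]
is a parallel isometry from $(TM_\reg,g')$ to $(TM_\reg,g)$.

Along a meridian, in the two polar frames, the equation for $\Psi$ is
\[
\del_\vt\Psi+\frac a2\,(e_3\Psi-\Psi e_3)=0 .
\]
The component of $\Psi$ that anticommutes with $e_3$ rotates with frequency $a\in(0,1)$. It is also periodic, so it vanishes. Hence $\Psi$ commutes with $e_3$, and the isometry preserves the oriented direction of each edge. This proves Theorem~\ref{thm:global}. \qed

\begin{proof}[Proof of Corollary \ref{cor:poly}]
The double of $P'$ has a vertex and a convex splitting, so the first part follows from Theorem~\ref{thm:global}. In the second part every edge of the triangulation is singular. On the interior of each tetrahedron the parallel isometry is a constant rotation, and it matches the directions of the six edges. Corresponding tetrahedra are therefore similar. Two tetrahedra with a common face have the same ratio of similarity, so this ratio is constant.
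\end{proof}

\section{Infinitesimal rigidity in all dimensions}\label{sec:local}

Let $M$ be as in Theorem~\ref{thm:local}, and let $\dot\ell$ satisfy $d\alpha(\dot\ell)=0$. We first encode $\dot\ell$ in a pair of tensors on $M_0$, and then apply a Bochner argument.

\subsection*{The variation of the connection}

On each $n$-simplex $T$, let $H_T$ be the symmetric endomorphism such that $I+tH_T$ changes the edge lengths by $t\dot\ell$, to first order.

Fix a ridge $\sigma$. Using the lengths $\ell+t\dot\ell$, lay out the simplices around $\sigma$ consecutively in $\R^{n-2}\times\R^2$, with $\sigma$ on the axis and the first facet in a fixed half-space. The last facet is the image of the first under a rotation whose angle has derivative zero at $t=0$. Differentiating the layout, we obtain skew-symmetric maps $W_{\sigma,T}$, for $T\supset\sigma$, such that the family $H_T+W_{\sigma,T}$ satisfies \eqref{eq:compat} across every facet containing $\sigma$.

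Suppose that $\sigma$ lies in the facet $T\cap T'$. Then $W_{\sigma,T}-W_{\sigma,T'}$ agrees with $H_{T'}-H_T$ on that facet. A skew-symmetric map is determined by its restriction to a hyperplane, so this difference does not depend on $\sigma$.

Let $m_\sigma$ be the minimum of the barycentric coordinates of the vertices of $\sigma$, and put $\phi_\sigma=m_\sigma/\sum_{\sigma'}m_{\sigma'}$. The function $\phi_\sigma$ vanishes outside the open star of $\sigma$. The denominator is bounded below by a multiple of the distance $r$ to the $(n-3)$-skeleton. Hence $|d\phi_\sigma|\le C/r$, and $d\phi_\sigma\in L^2$. On each $T$ define
\[
W=\sum_{\sigma\subset T}\phi_\sigma W_{\sigma,T},\qquad q=H_T+W,\qquad\theta=\n W .
\]
Then $q$ is bounded and $\theta\in L^2$. Across each facet, $W$ jumps by a constant and $q(u)$ is continuous for $u$ tangent to the facet.

In an orthonormal frame write $q_{jk}=\la qe_j,e_k\ra$ and $\theta_{ijk}=\la\theta(e_i)e_j,e_k\ra$. Repeated indices are summed. The last observation shows that, in the sense of distributions on $M_0$,
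\begin{equation}\label{eq:struct}
\n_iq_{jk}-\n_jq_{ik}=\theta_{ijk}-\theta_{jik},\qquad
\n_i\theta_{jkl}=\n_j\theta_{ikl}.
\end{equation}

\subsection*{The Bochner argument}

The integration by parts below is a linearized form of Witten's positive energy identity \cite{Wit}. It takes the place of the Weitzenb\"ock formula used in \cite{HK,MM}.

\begin{Prop}\label{prop:bochner}
Suppose that $q$ is bounded, that $\theta\in L^2$ is skew in its last two indices, and that \eqref{eq:struct} holds on $M_0$. Then $\theta=\n w$ for some $2$-form $w\in H^1$.
\end{Prop}

\begin{proof}
Define a $1$-form and a $3$-form by
\[
\tau_l=\theta_{iil},\qquad\gamma_{ijk}=\theta_{ijk}+\theta_{jki}+\theta_{kij}.
\]
The first equation of \eqref{eq:struct} shows that $\gamma$ is the exterior derivative of the skew part of $q$, and that $\tau_i=\n_i\,\tr q-\n_jq_{ij}$. In particular $d\gamma=0$. Both forms are obtained by differentiating bounded tensors, so the cutoffs \eqref{eq:cut} show that they are orthogonal to all parallel forms. Contracting the second equation gives
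\begin{equation}\label{eq:ricci}
\n_i\theta_{jil}=\n_j\tau_l,
\end{equation}
and one more contraction gives $\delta\tau=0$.

By Corollary~\ref{cor:sa} and \eqref{eq:weitz}, the operator $d+\delta$ is self-adjoint on $H^1$ with discrete spectrum, and its kernel is the space of parallel forms. So there is a form $\psi=\sum_p\psi_p$ in $H^1$ with $(d+\delta)\psi=\gamma-\tau$. Its components satisfy
\[
d\psi_2+\delta\psi_4=\gamma,\qquad d\psi_0+\delta\psi_2=-\tau .
\]
Compactly supported forms are dense in $H^1$. Hence $\delta\psi_4$ is orthogonal to $d\psi_2$ and to $\gamma$, and so vanishes. In the same way $d\psi_0=0$.

Put $w=\psi_2$. The pair $q'=q-w$, $\theta'=\theta-\n w$ again satisfies \eqref{eq:struct}, and now $\tau'=0$ and $\gamma'=0$. By \eqref{eq:ricci} we have $\n_i\theta'_{jil}=0$. As $\theta'_{jil}$ is skew in $i$ and $l$, this means that
\begin{equation}\label{eq:test}
\int\theta'_{jil}\,(\n_ic_{lj}-\n_lc_{ij})=0
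\end{equation}
for every smooth tensor $c$ compactly supported in $M_0$.

We may take $c=q'$ in \eqref{eq:test}. Indeed, $w$ is an $H^1$ limit of such tensors. Since $q$ is bounded, \eqref{eq:cut} shows that $d^\n(\chi_jq)\to d^\n q$ in $L^2$, and each $\chi_jq$ can be mollified. Using $\gamma'=0$, we compute
\[
\n_iq'_{lj}-\n_lq'_{ij}=\theta'_{ilj}+\theta'_{lji}=-\theta'_{jil}.
\]
Thus \eqref{eq:test} says that $\|\theta'\|^2=0$.
\end{proof}

\subsection*{Proof of Theorem \ref{thm:local}}

Apply Proposition~\ref{prop:bochner} to the pair constructed from $\dot\ell$. On each simplex $T$ we have $\n(W-w)=0$, so $Z_T=q-w$ is constant on $T$. Its symmetric part is $H_T$. The tangential part of $q$ is continuous across facets, and the two traces of $w$ on a facet agree. Hence $Z=(Z_T)$ satisfies \eqref{eq:compat}, and $\dot\ell$ is the derivative of $\ell_{tZ}$ at $t=0$. Proposition~\ref{prop:Z} now gives a).

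We have shown that the differential of $Z\mapsto\ell_Z$ at the origin has image $\ker d\alpha$. Restrict this map to a complement of the kernel of its differential. Near the origin its image is a submanifold $\calN$ through $\ell$, with tangent space $\ker d\alpha$, on which the angles, the linear holonomy and the tangent cones are constant. Since $d\alpha$ is injective on the normal space to $\calN$ at $\ell$, we have
\begin{equation}\label{eq: stab}
\mathrm{dist}(\ell',\calN)\le C\,|\alpha(\ell')-\alpha(\ell)|
\end{equation}
for all $\ell'$ near $\ell$.

Let $p\in\calN$ be nearest to $\ell'$. The Schl\"afli formula $\sum_\sigma\mathrm{vol}(\sigma)\,d\alpha_\sigma=0$ at $p$, together with \eqref{eq: stab}, gives
\[
\sum_\sigma\mathrm{vol}_p(\sigma)\,\big(\alpha_\sigma(\ell')-\alpha_\sigma(\ell)\big)
=O\big(|\ell'-p|^2\big)=O\big(|\alpha(\ell')-\alpha(\ell)|^2\big).
\]
If all the differences have the same sign, the left side is at least $c\,|\alpha(\ell')-\alpha(\ell)|$ in absolute value, with $c>0$. For $\ell'$ close enough to $\ell$ this forces $\alpha(\ell')=\alpha(\ell)$, and then $\ell'\in\calN$ by \eqref{eq: stab}. This proves b).

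Finally, the cosines and sines of the dihedral angles of a simplex are semialgebraic functions of its edge lengths. So the equations
\[
\exp\big(i\alpha_\sigma(\ell')\big)=\exp\big(i\alpha_\sigma(\ell)\big)\qquad\text{for all }\sigma
\]
define a semialgebraic set, which has finitely many connected components. The set where $\alpha(\ell')=\alpha(\ell)$ is a union of some of these components. By b), the linear holonomy and the tangent cones are constant on each of them. This proves c). \qed

\end{document}
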